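\documentclass[11pt]{amsart}
\usepackage{amssymb, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\allowdisplaybreaks

\begin{document}

\title{Zygmund's inequality for eigenfunctions of lattice polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Cooke and Zygmund says that the $L^2$-normalized Laplacian eigenfunctions of a flat $2$-torus are bounded in $L^4$, independently of the eigenvalue $\lambda^2$. By reflection, this carries over to rectangles and to three triangles, in which every eigenfunction is a trigonometric polynomial. For a general polygon, Blair, Ford, and Marzuola proved that $\|\phi\|_{L^4}\ll\lambda^{1/8}$. In this paper, we show that $\|\phi\|_{L^4}\ll 1$ for all eigenfunctions of any lattice (Veech) surface, and hence for all Dirichlet and Neumann eigenfunctions of any lattice polygon. This class contains every regular polygon and the L-shaped membrane. As a consequence, every weak limit of the measures $|\phi|^2\,\mathrm{d}x\,\mathrm{d}y$ is absolutely continuous, with a density in $L^2$.
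\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Let $M$ be a compact surface and let $\phi$ be an $L^2$-normalized solution of $-\Delta\phi=\lambda^2\phi$ on $M$. The norms $\|\phi\|_{L^p}$ with $p>2$ measure how unevenly the mass of $\phi$ is spread, and a basic problem is to relate their growth to the geometry of $M$. For $p=4$ and $M$ smooth and closed, Sogge \cite{Sogge} proved that
\begin{equation}
\|\phi\|_{L^4}\ll\lambda^{1/8}, \label{Sogge-bound}
\end{equation}
and the highest weight spherical harmonics show that the exponent cannot be lowered in general.

Flat tori lie at the other extreme. For them, Cooke \cite{Cooke} and Zygmund \cite{Zygmund} showed that
\begin{equation}
\|\phi\|_{L^4}\ll 1. \label{Zygmund-bound}
\end{equation}
The proof expands $\phi$ in a Fourier series and uses that a circle has at most two chords with a given length and direction. A bound without any loss in $\lambda$ passes to the limit, so \eqref{Zygmund-bound} implies that the weak limits of $|\phi|^2$ have densities in $L^2$; see \cite{Jakobson} for much more on these limits. When no explicit eigenfunctions are available, estimates close to \eqref{Zygmund-bound} have relied on number theory. An example is the bound $\ll_\varepsilon\lambda^\varepsilon$ of Ki \cite{Ki} for Hecke--Maass forms on the modular surface.

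Our interest is in plane polygons, with Dirichlet or Neumann boundary conditions. The inequality \eqref{Zygmund-bound} transfers by reflection to the integrable polygons, namely the rectangles and the equilateral, half-equilateral and right isosceles triangles. Every other polygon has a corner that diffracts waves. Blair, Ford, and Marzuola \cite{BFM} proved that \eqref{Sogge-bound} survives this diffraction, and we know of no better bound in the literature for any non-integrable polygon. Some information on the distribution of mass is available. Hassell, Hillairet, and Marzuola \cite{HHM} showed that a fixed proportion of it lies near the vertices, while Christianson \cite{Christianson} limited the concentration at a single point. If the angles are rational multiples of $\pi$, Marklof and Rudnick \cite{MR} showed that a density one subsequence of eigenfunctions equidistributes in the polygon (see also \cite{HM}). Their theorem does not cover the remaining eigenfunctions, which according to Bogomolny and Schmit \cite{BS} should include ``superscars'' that live on families of periodic orbits.

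To state our result, recall that a \textit{translation surface} $S$ is a closed connected surface glued from finitely many plane polygons by translations. It is flat away from a finite set of cone points, and an \textit{eigenfunction} of $S$ is a weak solution $\phi\in H^1(S)$ of $-\Delta\phi=\lambda^2\phi$. We say that $S$ is a \textit{lattice surface} if the derivatives of its orientation-preserving affine automorphisms form a lattice in $\mathrm{SL}_2(\R)$. A polygon with rational angles unfolds by reflections to a translation surface (see \cite{MT}), and it is called a \textit{lattice polygon} if this surface is a lattice surface. By the work of Veech \cite{Veech89,Veech92}, the regular $n$-gon is a lattice polygon for every $n$, and so is the right triangle with an angle $\pi/n$. Polygons made of squares of a grid, such as the L-shaped membrane, are further examples \cite{GJ}.

\begin{theorem}\label{MainTheorem}
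Let $S$ be a lattice surface. Then every eigenfunction $\phi$ of $S$ satisfies
\[ \|\phi\|_{L^4}\ll_S\|\phi\|_{L^2}. \]
The same holds for all Dirichlet and all Neumann eigenfunctions of a lattice polygon.
\end{theorem}

H\"older's inequality and weak compactness in $L^2$ give the following.

\begin{corollary}\label{MainCorollary}
Let $\phi$ range over the $L^2$-normalized eigenfunctions of a fixed lattice surface or lattice polygon. Then $\|\phi\|_{L^1}\gg1$, and $\int_A|\phi|^2\ll\mathrm{area}(A)^{1/2}$ for every measurable set $A$. Every weak limit of the measures $|\phi|^2\dd x\dd y$ is absolutely continuous, with a density in $L^2$.
\end{corollary}

\begin{remarks}$ $
\begin{enumerate}
\item[(1)] The proof splits $\phi$ according to the direction of propagation and estimates products of two transversal pieces. This scheme comes from Fourier restriction theory; see Fefferman \cite{Fefferman} and Tao, Vargas, and Vega \cite{TVV}. On a translation surface, the usual parabolic rescaling replaces $S$ by an affine image of it. We rescale until a saddle connection fits inside a wave packet, and then we expand $\phi$ in Fourier series along the parallel closed geodesics. On a torus, this last step is a form of Jarn\'ik's theorem \cite{Jarnik} on lattice points in short arcs.
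\item[(2)] The main difficulty that is absent on a torus comes from evanescent waves, which could be guided along a chain of saddle connections. We exclude them in Proposition \ref{Evanescent}, without computing any diffracted wave. Close to the threshold of propagation this requires a rationality property of the lengths of saddle connections, which we derive from a theorem of M\"oller \cite{Moller}.
\item[(3)] Theorem \ref{MainTheorem} is compatible with superscars, since the cylinders of a lattice surface have areas bounded from below. It rules out concentration on a single orbit, or on any other null set, along any subsequence.
\end{enumerate}
\end{remarks}

Section \ref{Background} collects the geometric and analytic tools, and Section \ref{Proof} contains the proof of Theorem \ref{MainTheorem}.

\section{Background}\label{Background}

We fix a lattice surface $S$ of genus at least $2$, and we let $\Sigma$ be its set of cone points of angle greater than $2\pi$. Implied constants may depend on $S$. We write $\jb{t}=1+|t|$, $D=-i\partial$ and $\widehat g(\xi)=\int g(t)e^{i\xi t}\dd t$, and $\avg_A$ denotes the mean value over $A$.

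\subsection{Lattice surfaces}

A \textit{saddle connection} is a straight segment with endpoints in $\Sigma$ and no point of $\Sigma$ in its interior. The corresponding vector of $\R^2$ is its \textit{holonomy vector}. We write $p+g$ for the point reached from $p\in S$ by moving along the vector $g$. For fixed $g$, this is defined for almost every $p$ and preserves area.

\begin{theorem}[{\cite{Veech89}, \cite[Thm.~1.3]{SW}}]\label{Veech}
The following hold.
\begin{enumerate}[(1)]
\item If a direction contains a saddle connection, then the union $\Gamma$ of all saddle connections in this direction is a finite graph containing $\Sigma$, and $S\setminus\Gamma$ is a finite union of cylinders foliated by parallel closed geodesics.
\item These directions form finitely many orbits under the affine automorphisms of $S$.
\item Any two non-parallel holonomy vectors satisfy $|\gamma\wedge\gamma'|\gg1$.
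\end{enumerate}
\end{theorem}

Let $L$ be the length of the shortest edge of $\Gamma$. Affine automorphisms preserve areas and ratios of parallel lengths. By (2), there are thus only finitely many possibilities for the graph $\Gamma$, the way the cylinders are attached to it, and its edge lengths divided by $L$. In particular, all edges and circumferences have length $\asymp L$, and each cylinder has area $\asymp1$ and height $\asymp1/L$.

We call the two boundary circles of a cylinder its \textit{ends}. Each edge of $\Gamma$ lies between two ends, and two consecutive corners at a vertex share an edge.

\subsection{Lengths of cycles of saddle connections}

We use affine maps to identify the cohomology of $S$ with that of $gS$, for $g\in\mathrm{GL}_2^+(\R)$.

\begin{theorem}[{M\"oller, \cite[Prop.~2.4]{Moller}}]\label{Moller}
There is a subspace $W\subset H^1(S,\Q)$ such that $W\otimes\C$ is the direct sum of the distinct Galois conjugates of the plane $\C\,\mathrm{d}x+\C\,\mathrm{d}y$. For every $g\in\mathrm{GL}_2^+(\R)$, the space $W\otimes\R$ is invariant under the Hodge star of $gS$.
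\end{theorem}

\begin{lemma}\label{Rationality}
Let $\mathcal G$ be a connected component of a graph $\Gamma$ as above. The signed length of any cycle in $\mathcal G$ is a rational linear combination of the lengths of the ends attached to $\mathcal G$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is horizontal, so that signed lengths are periods of $\mathrm{d}x\in W\otimes\R$. By linear algebra, it suffices to show that a class $w\in W$ which vanishes on the ends attached to $\mathcal G$ vanishes on all cycles in $\mathcal G$.

Let $V$ be the intersection of $W\otimes\R$ with the span of the Poincar\'e duals of the core curves of all horizontal cylinders. This space is defined over $\Q$ and contains $\mathrm{d}y$. Its complexification therefore meets each of the planes in Theorem \ref{Moller} nontrivially, and $2\dim V\geq\dim W$. Moreover, $V$ is isotropic, because the core curves are disjoint.

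For $t\geq1$, let $S_t$ be the surface $S$ stretched vertically by the factor $t$, and represent classes by harmonic forms on $S_t$. Isotropy means that $V\perp *V$, so $W\otimes\R=V\oplus *V$. Write $w=v+*v'$ with $v,v'\in V$. The stretch is $t$-quasiconformal, and hence $\|v'\|_{L^2(S_t)}^2\leq\|w\|_{L^2(S_t)}^2\ll_w t$.

Let $N_h$ be the $h$-neighborhood of $\mathcal G$ in $S_t$. For a small constant $c>0$ and $h\leq ct$, it retracts onto $\mathcal G$ and has one boundary circle for each end attached to $\mathcal G$. Classes in $V$ vanish on $N_{ct}$. There we thus have $v'=\mathrm{d}f$ with $f$ harmonic, and $*\mathrm{d}f$ has the same periods as $w$. In particular, $f$ has no flux through any boundary circle. For $e(h)=\int_{N_h}|\nabla f|^2$, Green's formula and the Poincar\'e inequality on each circle give
\[ e(h)=\int_{\partial N_h}f\,\partial_n f\ll\int_{\partial N_h}|\nabla f|^2=e'(h). \]
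It follows that $e(c)\ll_w t\exp(-c't)$ for some $c'>0$. The surface $N_c$ does not depend on $t$, so the period of $w$ along a fixed cycle of $\mathcal G$ is $O(e(c)^{1/2})$. We conclude by letting $t\to\infty$.
\end{proof}

\subsection{Eigenfunctions and multipliers}

Let $\phi$ be an $L^2$-normalized eigenfunction with $\lambda\geq1$, and put $d(p)=\dist(p,\Sigma)$. For some $c>0$ we have
\begin{equation}
\|\phi\|_{\infty}\ll\lambda^{1/2}\quad\text{and}\quad|\nabla\phi(p)|\ll\lambda^3d(p)^{c-1}. \label{APriori}
\end{equation}
The first bound is in \cite[Thm.~2]{BFM}. The second follows from the first by interior elliptic estimates. Near a cone point of angle $2\pi k$, these are applied in the coordinate $w=(x+iy)^{1/k}$, in which $-\Delta_w\phi=k^2|w|^{2k-2}\lambda^2\phi$. In particular, the integral of $|\nabla\phi|$ along any straight unit segment is $O(\lambda^3)$.

The operator $D_y$ is the self-adjoint generator of the vertical flow on $L^2(S)$. If $m=\widehat k$ with $k\in L^1(\R)$, then
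\[ m(D_y)f(p)=\int k(t)f(p+(0,t))\dd t. \]
We call $k$ the \textit{kernel} of $m(D_y)$. Its $L^1$-norm bounds the norm of $m(D_y)$ on every $L^p(S)$. The \textit{spectrum} of a function always refers to $D_y$. Functions with disjoint spectra are orthogonal, and the spectrum of a product of two bounded functions with compact spectra lies in the sum of these spectra. The operators $m(D_x)$ are defined in the same way. They need not commute with those above.

\subsection{Test functions with small support}

The next lemma is the dual form of the classical fact that a function with one-sided spectrum cannot vanish on an interval.

\begin{lemma}\label{Approximation}
Let $\varphi\in C_c^\infty(0,\infty)$, let $U\subset\R$ be an open interval and let $\varepsilon>0$. There is $g\in C_c^\infty(U)$ such that $\widehat g(\xi)=\varphi(\xi)+\xi\rho(\xi)$ for $\xi\geq0$, where $|\rho^{(i)}(\xi)|\leq\varepsilon\jb{\xi}^{-30}$ for $i=0,1,2$.
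\end{lemma}

\begin{proof}
Suppose that a tempered distribution supported in $[0,\infty)$ annihilates $\widehat g$ for all $g\in C_c^\infty(U)$. Its Fourier transform is the boundary value of a holomorphic function on the upper half-plane and vanishes on $U$, so it is zero. By the Hahn--Banach theorem, the functions $\widehat g$ are dense in the space of restrictions of Schwartz functions to $[0,\infty)$. Now choose $g_0$ with $\widehat{g_0}$ close to $\varphi(\xi)/\xi$, and take $g=ig_0'$.
\end{proof}

\subsection{Partitions of unity}

We use the following standard form of Whitney's construction (see \cite[\S 1.4]{Hormander}).

\begin{proposition}\label{PartitionUnity}
Let $\rho$ be a positive continuous function on a compact cube in $\R^d$, with $\rho(p')\asymp\rho(p)$ whenever $|p'-p|_\infty\leq\rho(p)$. There is a finite set of points $p$ of this cube for which the cubes $\{q:|q-p|_\infty\leq\rho(p)\}$ have bounded overlap, together with smooth functions $m_p$ that sum to $1$ on the given cube, are supported in $|q-p|_\infty\leq\rho(p)/2$, and satisfy $\partial^\alpha m_p\ll_\alpha\rho(p)^{-|\alpha|}$.
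\end{proposition}

\section{Proof of Theorem \ref{MainTheorem}}\label{Proof}

\subsection{Setup}

A Dirichlet or Neumann eigenfunction of a rational polygon extends, by odd or even reflection, to an eigenfunction of the unfolded surface. In genus one the theorem is \eqref{Zygmund-bound}. We may therefore take $S$ as in Section \ref{Background} and $\|\phi\|_2=1$. By \eqref{APriori}, we may also assume that $\lambda$ is large.

Fix $\chi_0\in C_c^\infty(-0.9,0.9)$ equal to $1$ on $[-0.8,0.8]$. Fix a smooth function $\Omega_0$ on $\R$ that equals $\sqrt{1-t^2}$ on $[-0.95,0.95]$, satisfies $\Omega_0''\leq-1$, and has bounded derivatives of each order $\geq2$. Put
\[ \Omega(\eta)=\lambda\Omega_0(\eta/\lambda)\quad\text{and}\quad v(\eta)=-\Omega'(\eta). \]
For $|\eta|\leq0.95\lambda$, the vector $(\Omega(\eta),\eta)$ has length $\lambda$ and slope $v(\eta)$. The part of $\phi$ that travels to the right is, up to a factor $2$,
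\[ u=\chi_0(D_y/\lambda)\phi+\frac{\chi_0(D_y/\lambda)}{\Omega(D_y)}D_x\phi. \]
This function is bounded by \eqref{APriori}, and $\|u\|_2\ll1$ since $\|\nabla\phi\|_2=\lambda$.

\begin{lemma}\label{Reduction}
It suffices to prove that $\|u\|_4\ll1$ for every lattice surface.
\end{lemma}

\begin{proof}
Applying this bound to $S$ and to its mirror image under $x\mapsto-x$, and adding, we get $\|\chi_0(D_y/\lambda)\phi\|_4\ll1$. After a rotation, the same holds with $D_x$. What remains of $\phi$ is
\[ \phi_0=(1-\chi_0(D_y/\lambda))(1-\chi_0(D_x/\lambda))\phi. \]
We claim that $|\phi_0(p)|\ll\jb{\lambda d(p)}^{-1}\|\phi\|_\infty$, which gives $\|\phi_0\|_4\ll1$ by \eqref{APriori}.

We may assume that $d=d(p)\geq1/\lambda$. Pull $\phi$ back to the plane disc of radius $d$ around $p$, and let $\zeta$ be a standard cutoff to the disc of radius $d/2$, equal to $1$ on that of radius $d/4$. Up to an acceptable error from the tails of the kernels, $\phi_0(p)$ is the value at the center of $m(D/\lambda)(\zeta\phi)$, where $m(\xi)=(1-\chi_0(\xi_1))(1-\chi_0(\xi_2))$. Since $m$ vanishes near the unit circle, all derivatives of $m(\xi)/(|\xi|^2-1)$ lie in $L^2(\R^2)$, so this quotient has an integrable kernel. Finally, $\lambda^{-2}(\Delta+\lambda^2)(\zeta\phi)\ll(\lambda d)^{-1}\|\phi\|_\infty$, because $|\nabla\phi|\ll\lambda\|\phi\|_\infty$ on the support of $\zeta$.
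\end{proof}

Up to a negligible error, $u$ solves an equation of first order in $x$.

\begin{lemma}\label{FirstOrder}
There are $k_1,k_2\in C_c^\infty(-\lambda^{-9/10},\lambda^{-9/10})$ with $\|k_i\|_1\ll1$ such that the function $u_*=\widehat{k_1}(D_y)\phi+\widehat{k_2}(D_y)\lambda^{-1}D_x\phi$ satisfies $u_*=u+O(\lambda^{-100})$ and $D_yu_*=D_yu+O(\lambda^{-100})$. On the set of points that are not joined to $\Sigma$ by a vertical segment of length at most $\lambda^{-9/10}$, the function $u_*$ is smooth and $D_xu_*=\Omega(D_y)u+O(\lambda^{-100})$ almost everywhere.
\end{lemma}

\begin{proof}
The two kernels that define $u$ are Schwartz functions at scale $1/\lambda$. We obtain $k_1,k_2$ by truncating them smoothly. On the set in question, we can differentiate under the integral sign, substitute $D_x^2\phi=(\lambda^2-D_y^2)\phi$, and move $D_y^2$ onto the kernel. Without the truncation the result would be $\Omega(D_y)u$. By \eqref{APriori}, the truncation costs $O_N(\lambda^{-N})$ in all three formulas.
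\end{proof}

\subsection{Fourier expansion along closed geodesics}\label{Sec-Fourier}

Let $\gamma=(a,b)$ be the shortest holonomy vector in its direction, and let $L=|\gamma|$. We call $\gamma$ \textit{short} if $a>0$, $|b|\leq0.95L$ and $L\leq C_0\lambda^{1/3}$. The constant $C_0$ depends only on $S$ and is determined in Section \ref{Sec-Sup}. For short $\gamma$, put
\[ \eta_\gamma=\lambda b/L,\qquad J=\lambda^{1/3}/L,\qquad H=(\lambda/L^3)^{1/2}, \]
so that $J,H\gg1$. On a cylinder $C$ parallel to $\gamma$ we use coordinates $(s,t)$, where $Ls$ is arc length in the direction of $\gamma$ and $(L/2\lambda)^{1/2}t$ is the distance from one of the ends. Then $s\in\R/\ell_C\Z$ and $0<t<H_C$, with $\ell_C\asymp1$ and $H_C\asymp H$. Separating variables, we obtain
\begin{equation}
\phi=e^{i\lambda Ls}\sum_j c_{C,j}(t)e^{ijs},\qquad c_{C,j}''=\nu_jc_{C,j},\qquad\nu_j=j\Big(1+\frac{j}{2\lambda L}\Big), \label{Modes}
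\end{equation}
where $j$ runs over $-\lambda L+(2\pi/\ell_C)\Z$. With $\varpi(t)=\sin(\pi t/H_C)$, define
\[ \mu_{C,j}=\avg_{[0,H_C]}|\varpi c_{C,j}|^2\quad\text{and}\quad M_\gamma=\sum_C\sum_j\jb{j/J}^{-2}\mu_{C,j}. \]

\begin{proposition}\label{Bessel}
There are $O(\lambda)$ short vectors, and $\sum_{\gamma\ \mathrm{short}}M_\gamma\ll1$.
\end{proposition}

\begin{proof}
Let $R_\gamma=\lambda^{2/3}/L$, and let $f$ be the function equal to $\varpi^2e^{i\lambda Ls}\sum_j\jb{j/J}^{-2}c_{C,j}e^{ijs}$ on each cylinder $C$. Then $\int_S\phi\overline f\asymp M_\gamma$ and $\|f\|_2^2\ll M_\gamma$. The operator $D_y-\eta_\gamma$ is a linear combination, with bounded coefficients, of $L^{-1}D_s-\lambda$ and $(\lambda/L)^{1/2}D_t$. For $c=c_{C,j}$, integration by parts gives
\[ \int|(\varpi^2c)'|^2=\int\big(((\varpi^2)')^2-\nu_j\varpi^4\big)|c|^2\ll\jb{\nu_j}\int|\varpi c|^2. \]
We also have $|j|/L+(\lambda/L)^{1/2}\jb{\nu_j}^{1/2}\ll R_\gamma\jb{j/J}$. Hence $f$ lies in $H_0^1$ of each cylinder, and so in the domain of $D_y$, and $\|(D_y-\eta_\gamma)f\|_2^2\ll R_\gamma^2M_\gamma$. If $\sigma$ is the spectral measure of $\phi$, the Cauchy--Schwarz inequality yields
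\[ M_\gamma\ll\int\jb{(\eta-\eta_\gamma)/R_\gamma}^{-2}\dd\sigma(\eta). \]

It is now enough to show that, for $\eta\in\R$ and $T\geq1$, only $O(T)$ short vectors satisfy $|\eta-\eta_\gamma|\leq TR_\gamma$. By Theorem \ref{Veech}(3), distinct short vectors have $|\eta_\gamma-\eta_{\gamma'}|\gg\lambda/(LL')$. This bounds their total number. It also shows that at most one of the vectors to be counted has $L\leq c\lambda^{1/3}/T$, if $c$ is small. Each remaining dyadic range $L\asymp L_0$ contains $O(TL_0\lambda^{-1/3})$ of them, and we sum over $L_0\ll\lambda^{1/3}$.
\end{proof}

The quantity $\mu_{C,j}$ controls a mode up to the boundary, unless the mode decays exponentially.

\begin{lemma}\label{ODE}
Write $c=c_{C,j}$, $\mu=\mu_{C,j}$ and $\nu=\nu_j$.
\begin{enumerate}[(1)]
\item If $\nu\leq H^{-2}$, then $\sup|c|\ll\mu^{1/2}$ and $\sup|c'|\ll\jb{\nu}^{1/2}\mu^{1/2}$.
\item If $\nu=\kappa^2$ with $\kappa>0$, then $|c'(0)+\kappa c(0)|\ll\mu^{1/2}/H$, and both $|c|$ and $|c'|$ attain their maxima at endpoints of $[0,H_C]$.
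\end{enumerate}
\end{lemma}

\begin{proof}
If $|\nu|H^2$ is bounded, then (1) follows by rescaling to $[0,1]$ and compactness. If $-\nu H^2$ is large, then $c$ is a sum of two almost orthogonal exponentials of constant modulus, and (1) is clear. For (2), integrate the identity $c'+\kappa c=(c'(0)+\kappa c(0))e^{\kappa t}$ against $\varpi^2$. The left hand side gives $O(\jb{\kappa H}\mu^{1/2})$ after an integration by parts, whereas $\int\varpi^2e^{\kappa t}\gg H\jb{\kappa H}$. Finally, $|c|^2$ and $|c'|^2$ are convex.
\end{proof}

\subsection{Evanescent modes}

We bound the decaying modes by matching the expansions \eqref{Modes} across the saddle connections.

\begin{proposition}\label{Evanescent}
Let $\gamma$ be short and put $Q=(M_\gamma+\lambda^{-10})^{1/2}$. For all $C$ and $j$, we have
\[ \sup\big(|c_{C,j}|+|c_{C,j}'|\big)\ll\jb{j}^{20}Q. \]
\end{proposition}

\begin{proof}
We have $\mu_{C,j}^{1/2}\ll\jb{j}Q$, so Lemma \ref{ODE}(1) covers the range $-\lambda^{1/2}\leq j\leq0$. For $|j|>\lambda^{1/2}$, the bound $O(\lambda^3)$ from \eqref{APriori} suffices. In both ranges we in fact obtain the exponent $16$. For $0<j\leq\lambda^{1/2}$, put $\kappa_j=\nu_j^{1/2}\asymp j^{1/2}$. Given an end $e$, measure $t$ from $e$ and let $a_{e,j}=c_{C,j}(0)$. By Lemma \ref{ODE}(2), we only have to show that $\jb{\kappa_j}|a_{e,j}|\ll\jb{j}^{20}Q$. Define
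\[ F_e(s)=\sum_{0<j\leq\lambda^{1/2}}a_{e,j}e^{ijs}\quad\text{and}\quad G_e(s)=\sum_{0<j\leq\lambda^{1/2}}\kappa_ja_{e,j}e^{ijs}. \]
Moving the origin of $s$ changes only the arguments of the coefficients. When we compare two ends along a common edge, we let their coordinates $s$ agree on that edge.

By \eqref{APriori} and dominated convergence, $\phi$ and $\partial_t\phi$ have traces in $L^1(e)$, with Fourier coefficients $c_{C,j}(0)$ and $c_{C,j}'(0)$. After removing the factor $e^{i\lambda Ls}$, these traces are $F_e$ and $-G_e$, up to series with coefficients $O(\jb{j}^{16}Q)$. Now $\phi$ is smooth across the interior of an edge. If the edge lies between $e$ and $e'$ and $g$ is a test function supported in its interior, it follows that
\begin{equation}
\Big|\int(F_e-F_{e'})g\dd s\Big|+\Big|\int(G_e+G_{e'})g\dd s\Big|\ll Q\|g\|_{C^{18}}. \label{Matching}
\end{equation}

Fix a power of two $j_0$ that is small in terms of $S$. Each end has at most one frequency $j_e\in(0,j_0]$, which we call \textit{slow}. We write $a_e$ and $\kappa_e$ for the corresponding $a_{e,j}$ and $\kappa_j$, and we set $a_e=\kappa_e=j_e=0$ if there is no slow frequency. Take $\varphi\in C_c^\infty(1/2,2)$ with $\sum_{T\in2^{\Z}}\varphi(\xi/T)=1$ for $\xi>0$, and put
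\[ \mathcal M=\max_e\sup_{T\geq j_0}T^{1/2}\jb{T}^{-20}\|\varphi(D_s/T)F_e\|_\infty\quad\text{and}\quad\mathcal B=\max_e\kappa_e|a_e|. \]
For every $T\in2^{\Z}$ we then have
\begin{equation}
T^{1/2}\|\varphi(D_s/T)F_e\|_\infty+\|\varphi(D_s/T)G_e\|_\infty\ll\jb{T}^{20}(\mathcal M+\mathcal B). \label{DyadicPieces}
\end{equation}

\textit{Step 1: for each $\varepsilon>0$ and $\lambda$ large, $\mathcal M\leq\varepsilon\mathcal B+O_\varepsilon(Q)$.} Let $j_0\leq T\leq2\lambda^{1/2}$. The function $|\varphi(D_s/T)F_e|$ is well defined on $e$. Let it be maximal at a point $s_0$ of an edge between $e$ and $e'$. We have
\begin{equation}
2T^{1/2}\varphi(D_s/T)F_e=T^{1/2}\varphi(D_s/T)(F_e-F_{e'})+\varphi_T(D_s/T)(G_e+G_{e'}), \label{Separate}
\end{equation}
where $\varphi_T(\xi)=\varphi(\xi)\xi^{-1/2}(1+T\xi/(2\lambda L))^{-1/2}$. As $\lambda\to\infty$, this function tends to $\varphi(\xi)\xi^{-1/2}$ in $C^2$, uniformly in $T$. For a small constant $c$ and one of the two intervals $U=\pm(0,c)$, the set $s_0+U/T$ lies in the edge. Apply Lemma \ref{Approximation} on $U$ to $\varphi$ and to $\varphi(\xi)\xi^{-1/2}$, obtaining $g_1$ and $g_2$. On the right hand side of \eqref{Separate}, replace $\varphi$ by $\widehat{g_1}$ and $\varphi_T$ by $\widehat{g_2}$. By \eqref{Matching}, the value at $s_0$ of the new expression is $O_\varepsilon(\jb{T}^{20}Q)$. Splitting the error into dyadic pieces $j\asymp T'$ and using \eqref{DyadicPieces}, we see that it is
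\[ \ll\varepsilon\sum_{T'}\frac{T'}{T}\jb{T'/T}^{-28}\Big(1+\Big(\frac{T}{T'}\Big)^{1/2}\Big)\jb{T'}^{20}(\mathcal M+\mathcal B)\ll\varepsilon\jb{T}^{20}(\mathcal M+\mathcal B). \]
Since $\mathcal M$ is finite, the claim follows after renaming $\varepsilon$.

\textit{Step 2: $\mathcal M+\mathcal B\ll Q$.} For $j>j_0$ we have $\jb{\kappa_j}|a_{e,j}|\ll\jb{j}^{20}\mathcal M$. Put the origin at the midpoint of an edge, and use \eqref{Matching} with a fixed even function $g\geq0$ of integral $1$. Since $j_0$ is small, $\widehat g(j)\in[1/2,1]$ for $0\leq j\leq j_0$. We obtain
\begin{equation}
|\widehat g(j_e)a_e-\widehat g(j_{e'})a_{e'}|+|\kappa_e\widehat g(j_e)a_e+\kappa_{e'}\widehat g(j_{e'})a_{e'}|\ll\mathcal M+Q. \label{SlowMatching}
\end{equation}
Eliminating $a_{e'}$ gives $(\kappa_e+\kappa_{e'})|a_e|\ll\mathcal M+Q$. Thus $\mathcal B\ll\mathcal M+Q$, and Step 1 with a small $\varepsilon$ proves the claim.

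\textit{Step 3: $a_e\ll Q$.} Fix a component $\mathcal G$ of the graph of saddle connections parallel to $\gamma$. Let $\mathcal A=\max|a_e|$ and $\kappa=\max\kappa_e$, where $e$ runs over the ends attached to $\mathcal G$. We may assume that $\mathcal A/Q$ is large and, by Lemma \ref{ODE}(1), that $\kappa\geq1/H$.

The slow mode $a_ee^{i(\lambda L+j_e)s}$ is a function on $e$. Since $j_e|a_e|\ll\mathcal B\ll Q$, the estimate \eqref{SlowMatching} shows that the slow modes on the two sides of an edge differ by $O(Q)$ along the whole edge. Hence, at a vertex $p$, the values of the slow modes in all the corners are within $O(Q)$ of a single number $A(p)$. For an edge from $p$ to $p'$ of length $l$ in the coordinate $s$, we have
\[ A(p')=e^{i\lambda Ll}A(p)+O(Q). \]
In particular $|A(p)|=\mathcal A+O(Q)$ for all $p$.

Choose a spanning tree of $\mathcal G$, and let $l$ now be the signed length of one of its fundamental cycles. Going around this cycle, we get $e^{i\lambda Ll}=1+O(Q/\mathcal A)$. On the other hand, the length $\ell_e$ of an end satisfies $e^{i\lambda L\ell_e}=e^{-ij_e\ell_e}=1+O(\kappa^2)$. By Lemma \ref{Rationality}, we have $ql=\sum_e q_e\ell_e$ with integers $q\geq1$ and $q_e$. These can be taken bounded, since there are only finitely many possible graphs. So $e^{iq\lambda Ll}=1+O(\kappa^2)$, and as $e^{i\lambda Ll}$ is close to $1$, we conclude that
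\[ e^{i\lambda Ll}=1+O(\kappa^2). \]

Transporting the argument of one of the numbers $A(p)$ along the tree, we find unimodular numbers $\varrho(p)$ such that $A(p)=\mathcal A\varrho(p)+O(Q)$ and such that, for every edge from $p$ to $p'$ of length $l$, we have $\varrho(p')=e^{i\lambda Ll+i\delta}\varrho(p)$ with a real $\delta\ll\kappa^2$. Extend $\varrho$ to this edge as $\varrho(p)e^{i\lambda Ls+i\delta h(s/l)}$, where $h$ is a fixed smooth function equal to $0$ near $0$ and to $1$ near $1$. On each end $e$, with the origin at a vertex $p_e$, the function $\varrho e^{-i(\lambda L+j_e)s}$ is then smooth and periodic, and it equals $\varrho(p_e)+O(\kappa^2)$ in $C^{30}$.

The traces of $\partial_t\phi$ from the two sides of an edge are integrable and opposite. By Step 2, their Fourier coefficients are $O(\jb{j}^{20}Q)$. Using Lemma \ref{ODE}(2) for the slow one, we obtain
\[ 0=\sum_e\int_e\partial_t\phi\,\overline\varrho\dd s=-\sum_e\ell_e\kappa_ea_e\overline{\varrho(p_e)}+O(Q/H+\kappa^2Q). \]
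Each $a_e\overline{\varrho(p_e)}$ has real part at least $\mathcal A/2$. Therefore $\kappa\mathcal A\ll Q/H+\kappa^2Q\ll\kappa Q$.
\end{proof}

\subsection{Rescaling and a smooth partition of unity}

For $\eta\in\R$ and $R>0$, let $S_{\eta,R}$ be the image of $S$ under the linear map
\begin{equation}
(x,y)\longmapsto\big(R^2x/\lambda,\ R(y-v(\eta)x)\big). \label{Rescaling}
\end{equation}
This map takes a wave packet with spectrum in $[\eta-R,\eta+R]$ to a region of unit size. Let $n(\eta,R)$ be the length of the shortest saddle connection of $S_{\eta,R}$. For $t\geq1$, we see from \eqref{Rescaling} that
\begin{equation}
t\,n(\eta,R)\leq n(\eta,tR)\leq t^2n(\eta,R)\quad\text{and}\quad n(\eta',R)\ll\jb{(\eta'-\eta)/R}\,n(\eta,R). \label{n-variation}
\end{equation}
The disc of radius $n(\eta,R)/2$ around a cone point is embedded, and $S_{\eta,R}$ has area $\asymp R^3/\lambda$. For $|\eta|,R\leq\lambda$, this gives the second of the bounds
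\begin{equation}
R^2/\lambda\ll n(\eta,R)\ll(R^3/\lambda)^{1/2}, \label{n-size}
\end{equation}
while the first holds because the saddle connections of $S$ have length $\gg1$. For $|\eta|\leq\lambda$, define $r(\eta)$ by $n(\eta,r(\eta))=1$, so that $\lambda^{1/3}\ll r(\eta)\ll\lambda^{1/2}$.

We call $(\eta,R)$ \textit{admissible} if $|\eta|,R\leq\lambda$ and $n(\eta,R)\gg1$. For such a pair, \eqref{n-variation} implies
\begin{equation}
\frac{R}{T\,n(\eta,R)}\ll r(\eta')\ll T^{1/2}R,\qquad\text{where }T=\jb{(\eta'-\eta)/R}. \label{r-variation}
\end{equation}
Indeed, for $t\geq1$ we have $n(\eta',R/t)\ll T\,n(\eta,R)/t$ and $n(\eta',tR)\gg t/\jb{T/t}$.

By \eqref{r-variation}, Proposition \ref{PartitionUnity} applies to the function $r$ on $[-0.9\lambda,0.9\lambda]$. It provides a finite set $\Theta$ and a decomposition
\[ u=\sum_{\theta\in\Theta}u_\theta,\qquad u_\theta=m_\theta(D_y)u. \]
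Define
\[ \mathcal E=\sum_{\theta}\|u_\theta\|_\infty^2\quad\text{and}\quad E(\eta,R)=\lambda^{-10}+\sum_\theta\jb{(\theta-\eta)/R}^{-10}\|u_\theta\|_\infty. \]
If $(\eta,R)$ is admissible and $|\theta-\eta|/R$ is large, then the spectrum of $u_\theta$ has distance at least $|\theta-\eta|/2$ from $\eta$, by \eqref{r-variation}. Hence, for $m$ in any bounded set of Schwartz functions,
\begin{equation}
\big\|m\big((D_y-\eta)/R\big)u\big\|_\infty\ll E(\eta,R). \label{Envelope}
\end{equation}
Only finitely many Schwartz seminorms of $m$ enter here.

We say that a family of admissible pairs is \textit{sparse} if each region $\{|\eta-\eta_0|\leq R_0,\ R_0\leq R\leq2R_0\}$ contains $O(1)$ of its members. The pairs $(\theta,r(\theta))$ with $\theta\in\Theta$ form such a family.

\begin{lemma}\label{SparseSum}
For any sparse family, $\sum n(\eta,R)^{-2}E(\eta,R)^2\ll1+\mathcal E$.
\end{lemma}

\begin{proof}
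Write $n=n(\eta,R)$. By \eqref{r-variation}, there are $O(nT^2)$ points of $\Theta$ within distance $TR$ of $\eta$, for $T\geq1$. The Cauchy--Schwarz inequality therefore gives
\[ n^{-2}E(\eta,R)^2\ll\lambda^{-20}+n^{-1}\sum_\theta\jb{(\theta-\eta)/R}^{-10}\|u_\theta\|_\infty^2. \]
The family has $O(\lambda)$ members. Fix $\theta$, and consider those with $\jb{(\theta-\eta)/R}\asymp T$. There are $O(T)$ of them in each dyadic range of $R$. By \eqref{r-variation}, they satisfy $n^{-1}\ll Tr(\theta)/R$ and $R\gg T^{-1/2}r(\theta)$. Their total weight is thus $O(T^{-10+5/2})$, which is summable over dyadic $T$.
\end{proof}

\subsection{Sup-norms of the smallest pieces}\label{Sec-Sup}

From now on, $\beta$ denotes the Fourier transform of a fixed even, nonnegative function in $C_c^\infty(-1/10,1/10)$ of integral $1$. Note that $\beta\geq1/2$ on $[-1,1]$.

\begin{proposition}\label{SupNorms}
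We have $\mathcal E\ll1$.
\end{proposition}

\begin{proof}
Fix $\theta\in\Theta$ and let $R=r(\theta)$. Choose a holonomy vector $\gamma=\gamma_\theta=(a,b)$ of $S$, with $a\geq0$, whose length in $S_{\theta,R}$ is $1$. Then $a\ll\lambda^{1/3}$ and $|b-v(\theta)a|\ll\lambda^{-1/3}$. Since $L=|\gamma|\gg1$, the vector $\gamma$ is short for a suitable $C_0$, and $|\theta-\eta_\gamma|\ll\lambda^{2/3}/L$.

The function $j(\eta)=a\Omega(\eta)+b\eta-\lambda L$ has a double zero at $\eta_\gamma$, and $-j''\asymp L/\lambda$. Thus $j_\theta:=j(\theta)$ satisfies
\begin{equation}
0\leq-j_\theta\ll J. \label{jtheta}
\end{equation}
The choice of $\gamma$ also means that $R|j'(\theta)|+R^2|j''(\theta)|\asymp1$. It follows that the set where $|j(\eta)-j_\theta|\leq1$ consists of at most two intervals of length $O(R)$, and that any $\theta'$ in this set with $\gamma_{\theta'}=\gamma$ has $r(\theta')\asymp R$. So, for fixed $\gamma$, a unit interval contains $j_\theta$ for only $O(1)$ points $\theta$ with $\gamma_\theta=\gamma$.

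Let $\Psi=\beta((D_y-\theta)/R)u_*$. Dividing $m_\theta$ by this multiplier, we see that $\|u_\theta\|_\infty\ll\|\Psi\|_\infty+\lambda^{-100}$. The value $\Psi(p)$ is an integral of $\phi$ and $\lambda^{-1}D_x\phi$, against kernels of bounded $L^1$-norm, over the vertical segment centered at $p$ that has length $1/4$ in $S_{\theta,R}$. For almost every $p$, this segment misses $\Sigma$. Its translates by $t\gamma$ then miss $\Sigma$ either for all $t\in[0,1/8]$ or for all $t\in[-1/8,0]$. Otherwise, the first cone points met on the two sides would be joined by a saddle connection of length at most $1/2$ in $S_{\theta,R}$.

On the interval so obtained, put $f(t)=e^{-i(\lambda L+j_\theta)t}\Psi(p+t\gamma)$. By Lemma \ref{FirstOrder}, differentiating $f$ inserts the multiplier $i(j(D_y)-j_\theta)$, up to a negligible error. Hence $f'\ll E(\theta,R)$ by \eqref{Envelope}. Given a small $\delta>0$, let $g\geq0$ be a smooth function of integral $1$, supported in $(0,\delta)$ or $(-\delta,0)$ as appropriate. Then
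\[ |\Psi(p)|\leq\Big|\int fg\Big|+O\big(\delta E(\theta,R)\big). \]
The parallelogram swept out by our segment contains no cone point. In $\int fg$ we may therefore integrate along the direction $\gamma$ first, and insert the expansion \eqref{Modes}. With $B_{C,j}=\sup(|c_{C,j}|+(\lambda L)^{-1/2}|c_{C,j}'|)$, we obtain for any $N$ that
\[ \|u_\theta\|_\infty^2\leq O_{\delta,N}\Big(\sum_{C,j}\jb{j-j_\theta}^{-N}B_{C,j}^2\Big)+O\big(\delta^2E(\theta,r(\theta))^2\big). \]

We take $N=50$ and sum over the points $\theta$ with a given $\gamma_\theta=\gamma$. If $-\lambda^{1/2}\leq j\leq0$, then $\sum_\theta\jb{j-j_\theta}^{-50}\ll\jb{j/J}^{-2}$ by \eqref{jtheta}, and $B_{C,j}^2\ll\mu_{C,j}$ by Lemma \ref{ODE}(1). For all other $j$, the sum over $\theta$ is $O(\jb{j}^{-49})$, and Proposition \ref{Evanescent} applies. The first term thus contributes $O_\delta(M_\gamma+\lambda^{-10})$. By Proposition \ref{Bessel} and Lemma \ref{SparseSum},
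\[ \mathcal E\leq O_\delta(1)+O\big(\delta^2(1+\mathcal E)\big). \]
Since $\mathcal E$ is finite, a small choice of $\delta$ completes the proof.
\end{proof}

\subsection{Propagation in flat regions}\label{Sec-Propagation}

Let $V_0=2\sup|\Omega_0''|$ and $K=10^6V_0$. By a \textit{bump} we mean a function in $C_c^\infty(-1,1)$ with $C^{100}$-norm at most $1$.

Fix an admissible pair $(\eta,R)$ for which $n=n(\eta,R)$ is sufficiently large, and write $E=E(\eta,R)$. In this subsection we work on $S'=S_{\eta,R}$, whose coordinates we call $(x,y)$ again. The diameter of $S'$ is $O(\lambda)$. By \eqref{n-size}, we have $1+R\lambda^{-9/10}\leq n^{1/2}$. The equation of Lemma \ref{FirstOrder} becomes
\[ D_xu_*=\omega(D_y)u+O(\lambda^{-95}),\qquad\omega(\xi)=\lambda R^{-2}\big(\Omega(R\xi)+v(\eta)R\xi\big). \]
Here $\omega'(\eta/R)=0$ and $1\leq-\omega''\leq V_0/2$, and the higher derivatives of $\omega$ are bounded. Let $w=\chi(D_y-\xi_0)u$, where $\chi$ is a bump and $|\xi_0-\eta/R|\leq K$. Let $V\geq1$ be a constant that bounds $|\omega'|$ on $[\xi_0-2,\xi_0+2]$. If $\xi_0=\eta/R$, we can take $V=V_0$.

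A \textit{flat region} is a convex open set $\mathcal U\subset\R^2$ together with a map to $S'\setminus\Sigma$ that is locally a translation. This map need not be injective, and we use it to regard functions on $S'$ as functions on $\mathcal U$. Let $X$ be the projection of $\mathcal U$ to the $x$-axis.

\begin{lemma}\label{Localization}
Let $\zeta$ be a smooth function on $X\times\R$, with $|\zeta|+|\nabla\zeta|\ll1$, whose support has vertical distance at least $n^{1/2}$ from the complement of $\mathcal U$. Let $\delta$ denote the distance to the set $\{\zeta\neq1\}$, and assume that $\delta\ll\lambda$. There is a function $\widetilde w\ll E$ on $X\times\R$, with frequencies in $y$ contained in $[\xi_0-1,\xi_0+1]$, such that
\[ (D_x-\omega(D_y))\widetilde w\ll E\jb{\delta}^{-10}\ \text{ on }X\times\R,\qquad\widetilde w-w\ll E\jb{\delta}^{-10}\ \text{ a.e. on }\mathcal U. \]
It is invariant under any translation that preserves $\zeta$ and the map $\mathcal U\to S'$.
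\end{lemma}

\begin{proof}
For almost every $x\in X$, the map to $S'$ extends to the whole line $\{x\}\times\R$ by the vertical flow, and this extension is compatible with multipliers in $D_y$. Let $\Psi=\beta(D_y-\xi_0)u$ and $\Psi_*=\beta(D_y-\xi_0)u_*$, and let $P=(\chi/\beta)(D_y-\xi_0)$. Then $w=P\Psi$, and we define $\widetilde w=P(\zeta\Psi_*)$. On the support of $\zeta$, the function $\Psi_*$ is smooth and $D_x\Psi_*=\omega(D_y)\Psi+O(\lambda^{-95})$. Write $\omega_0=\omega(D_y)-\omega(\xi_0)$. Up to errors $O(\lambda^{-90})$, we find that
\begin{align*}
\widetilde w-w&=-P((1-\zeta)\Psi),\\
(D_x-\omega(D_y))\widetilde w&=P((D_x\zeta)\Psi)-P((1-\zeta)\omega_0\Psi)+\omega_0P((1-\zeta)\Psi).
\end{align*}
By \eqref{Envelope}, both $\Psi$ and $\omega_0\Psi$ are $O(E)$. The kernels of $P$ and $\omega_0P$ are $O(\jb{y}^{-20})$. Since $\lambda^{-90}\ll E\jb{\delta}^{-10}$, the bounds follow.
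\end{proof}

A \textit{box} is a flat region that is a translate of $(0,l)\times(-h,h)$, where $h=100Vl$ and $n\ll h\ll\lambda$. Its \textit{core} is the part where $|y|<h/4$. Fix $\widetilde\chi\in C_c^\infty(-2,2)$ with values in $[0,1]$ and equal to $1$ on $[-1,1]$.

\begin{lemma}\label{Box}
For almost every $x_0\in(0,l)$, we have $w=W+O(En^{-4})$ almost everywhere on the core, where
\[ W(x,\cdot)=e^{i(x-x_0)\omega(D_y)}\widetilde\chi(D_y-\xi_0)\big[\mathbf 1_{|y|<h/2}\,w(x_0,\cdot)\big]. \]
In particular,
\begin{equation}
\avg_{\mathrm{core}}|w|^2\ll\avg_{|y|<h}|w(x_0,y)|^2+E^2n^{-8}. \label{Flux}
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{Localization} with a function $\zeta(y)$ that equals $1$ for $|y|\leq0.8h$ and vanishes for $|y|\geq0.9h$, and write $\widetilde w$ by Duhamel's formula with initial time $x_0$. For $|x|\leq l$, the kernel of $e^{ix\omega(D_y)}\widetilde\chi(D_y-\xi_0)$ is bounded. It is $O(|y|^{-10})$ for $|y|\geq h/4$, by non-stationary phase. Hence the data and the source in $|y|\geq h/2$ contribute $O(Eh^{-8})$ on the core. In $|y|<h/2$, both the source and $\widetilde w-w$ are $O(Eh^{-10})$, so they contribute $O(Eh^{-8})$ as well. This proves the first claim, and \eqref{Flux} follows from Plancherel's theorem.
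\end{proof}

The next lemma says that a wave crossing a cylinder transversally spreads evenly over its height.

\begin{lemma}\label{Levels}
Let $\xi_0=\eta/R$. Let $C$ be a cylinder of $S'$ of height $\gg n$ and area $\gg\mathrm{area}(S')$, in a direction $(\epsilon,1)$ with $|\epsilon|\leq40/K$. Fix $c>0$. Then every closed geodesic $\mathcal L$ of $C$ at distance at least $cn$ from the ends satisfies
\[ \avg_{\mathcal L}|w|^2\ll_c\avg_{S'}|w|^2+E^2n^{-8}. \]
\end{lemma}

\begin{proof}
We may assume that $c$ is small. The universal cover of $C$ is a flat region $\{0<t<h\}$, where $t=x-\epsilon y$. Apply Lemma \ref{Localization} with a function $\zeta(t)$ that equals $1$ on $[cn/2,h-cn/2]$ and is supported in $[cn/4,h-cn/4]$. In the coordinates $(t,y)$, the functions $\widetilde w$ and $f=(D_x-\omega(D_y))\widetilde w$ are periodic in $y$. Let $\widetilde w_k(t)$ and $f_k(t)$ be their coefficients of $e^{iky}$. On these, $D_x$ acts as $D_t$ and $D_y$ acts as $k-\epsilon D_t$.

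We modify $\omega$ outside $[\xi_0-1,\xi_0+1]$ so that $|\omega'|\leq V_0$ on $\R$ and the higher derivatives stay bounded. Since $|\epsilon|V_0<1/2$, there is a unique $\xi_k$ with $\xi_k+\epsilon\omega(\xi_k)=k$. Put $q_k(\xi)=(\omega(\xi)-\omega(\xi_k))/(\xi-\xi_k)$. On the $k$-th coefficient we have $D_y-\xi_k=-\epsilon(D_t-\omega(\xi_k))$, and so
\[ D_x-\omega(D_y)=\big(1+\epsilon q_k(D_y)\big)\big(D_t-\omega(\xi_k)\big). \]
The multiplier $\widetilde\chi(\xi-\xi_0)/(1+\epsilon q_k(\xi))$ has kernel $O(\jb{y}^{-20})$, uniformly in $k$. Therefore
\[ \big|\partial_t\big(e^{-i\omega(\xi_k)t}\widetilde w_k(t)\big)\big|\ll\int\jb{y}^{-20}|f_k(t-\epsilon y)|\dd y. \]
Let $N(t)$ be the root mean square of $\widetilde w$ over the closed geodesic at level $t$. By Parseval's identity and Minkowski's inequality, $N'(t)\ll E\min(t,h-t)^{-10}$ for $cn\leq t\leq h-cn$. In this range $N$ is thus constant up to $O(En^{-4})$, and $\widetilde w=w+O(En^{-4})$. We conclude by comparing $\mathcal L$ with the average over the middle third of $C$.
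\end{proof}

\subsection{The bilinear estimate}

\begin{proposition}\label{Bilinear}
Let $(\eta_1,R)$ and $(\eta_2,R)$ be admissible, with $KR/20\leq|\eta_1-\eta_2|\leq KR$. Let $u_i=\chi_i((D_y-\eta_i)/R)u$ for bumps $\chi_1,\chi_2$. Then, on $S$,
\[ \|u_1u_2\|_2^2\ll\|u_1\|_2^2\|u_2\|_2^2+n(\eta_1,R)^{-8}E(\eta_1,R)^4. \]
\end{proposition}

\begin{proof}
The values of $n$ and $E$ at the two pairs are comparable. By \eqref{Envelope}, we may assume that $n$ is large. Let $\gamma$ be a shortest saddle connection of $S_{\eta_1,R}$. The surfaces $S_{\eta_1,R}$ and $S_{\eta_2,R}$ differ by a bounded shear that changes all finite slopes by at least $K/20$. On one of them, $\gamma$ therefore has a direction $(\epsilon,1)$ with $|\epsilon|\leq40/K$. By symmetry we take this surface to be $S'=S_{\eta_1,R}$, remembering only that $\gamma$ has length $\asymp n$ on it. We use the notation of Section \ref{Sec-Propagation} and put
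\[ \mathfrak m=\avg_{S'}|u_1|^2+E^2n^{-8}. \]
Let $\Gamma$ be the graph of saddle connections parallel to $\gamma$. By Theorem \ref{Veech}, its edges and the circumferences of its cylinders have length $\asymp n$. The cylinders have area $\gg\mathrm{area}(S')\gg n^2$, and hence height $\gg n$. So Lemma \ref{Levels} applies to $u_1$ in each of them.

We first show that, for every fixed $A$,
\begin{equation}
\int_{\dist(\cdot,\Gamma)\leq An}|u_1|^2\ll_A n^2\mathfrak m. \label{Layer}
\end{equation}
For any fixed $c>0$, Lemma \ref{Levels} gives this bound for the part where $\dist(\cdot,\Gamma)\geq cn$. For the rest we use boxes with $V=V_0$ and with $h$ a small multiple of $n$. At each cone point, taken as the origin, we use the boxes $\{0<\pm x<l,\ |y|<h\}$, one for each horizontal ray issuing from it. To these we add $O(1)$ smaller boxes centered at points of $\Gamma$, so that the cores cover almost all of the $cn$-neighborhood of $\Gamma$, for some $c>0$. In each of these boxes, with the origin at the cone point or at the center, the distance to $\Gamma$ is $\asymp|x-\epsilon y|$, and $|\epsilon y|\leq l/100$. The part where $|x|\geq l/4$ thus lies at distance $\asymp n$ from $\Gamma$. Averaging \eqref{Flux} over $|x_0|\geq l/4$, we find that the mean of $|u_1|^2$ over each core is $O(\mathfrak m)$. This proves \eqref{Layer}.

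From now on we use boxes with a constant $V$ that is valid for both $u_1$ and $u_2$. We take the boxes at the cone points as before, with $l=l_0\asymp n$. For each $p$ with $d(p)=\dist(p,\Sigma)\geq l_0/2$, we also take the box $B_p$ centered at $p$ with $h=d(p)/10$. We claim that each of these boxes $B$ satisfies
\begin{equation}
\avg_B|u_1|^2\ll\mathfrak m. \label{BoxAverage}
\end{equation}
Closed geodesics of $S'$ have length at least $n$, so a box of diameter $O(n)$ covers its image with bounded multiplicity. For the boxes at the cone points, and for $B_p$ with $d(p)\ll n$, the claim thus follows from \eqref{Layer}. If $d(p)/n$ is large, then $\dist(p,\Gamma)\geq d(p)/2$. In this case $B_p$ lies in a rectangle of comparable area that consists of whole periods of closed geodesics at distance $\gg n$ from $\Gamma$, and we use Lemma \ref{Levels}.

Let $W_1,W_2$ be the functions that Lemma \ref{Box} associates with $u_1,u_2$ on $B$. On the product of their frequency intervals, the map $(\xi,\xi')\mapsto(\xi+\xi',\omega(\xi)+\omega(\xi'))$ is injective and has Jacobian $\gg1$ in absolute value. Plancherel's theorem then gives the classical bilinear estimate
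\[ \|W_1W_2\|_{L^2(\R^2)}\ll\|W_1(0,\cdot)\|_{L^2(\R)}\|W_2(0,\cdot)\|_{L^2(\R)}. \]
We choose $x_0$ for each $W_i$ so that $\|W_i(0,\cdot)\|_2^2\ll h\avg_B|u_i|^2$. As the core has area $\asymp h^2$, we deduce from \eqref{BoxAverage} that
\[ \avg_{\mathrm{core}(B)}|u_1u_2|^2\ll\mathfrak m\,\avg_B|u_2|^2+E^4n^{-8}. \]

The cores of the boxes at the cone points cover almost all of $\{d<l_0\}$. For $B=B_p$, we integrate the last bound over $p$. Translations preserve area and $d\asymp d(p)$ on $B_p$. By Fubini's theorem, the integral of the left hand side is therefore $\gg\int_{d\geq l_0}|u_1u_2|^2$, and that of $\avg_{B_p}|u_2|^2$ is $\ll\int_{S'}|u_2|^2$. Altogether,
\[ \avg_{S'}|u_1u_2|^2\ll\mathfrak m\,\avg_{S'}|u_2|^2+E^4n^{-8}. \]
The result follows, since $u_2\ll E$ and averages over $S'$ and $S$ agree.
\end{proof}

\subsection{Final estimates}

We decompose the quadrilinear form $\int|u|^4$ in the manner of Coifman and Meyer \cite{CM}. For a Schwartz function $m$ on $\R^4$, write $m(\xi)=\int k(t)e^{i(\xi_1t_1+\xi_2t_2-\xi_3t_3-\xi_4t_4)}\dd t$. With $u^t(p)=u(p+(0,t))$, put
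\[ \Lambda(m)=\int_{\R^4}k(t)\int_Su^{t_1}u^{t_2}\overline{u^{t_3}u^{t_4}}\dd x\dd y\dd t. \]
Let $m(\xi)=\prod_i\chi(\xi_i/\lambda)$, where $\chi\in C_c^\infty(-1,1)$ is real and equal to $1$ on $[-0.9,0.9]$. Then $\Lambda(m)=\|u\|_4^4$.

By \eqref{r-variation}, Proposition \ref{PartitionUnity} applies on $[-\lambda,\lambda]^4$ to the function
\[ \rho(\xi)=r(\xi_1)+K^{-1}\max_{i,j}|\xi_i-\xi_j|. \]
Thus $\|u\|_4^4=\sum_p\Lambda(m\,m_p)$. For a center $p=(\eta_1,\dots,\eta_4)$, let $R=\rho(p)$ and $I_i=[\eta_i-R,\eta_i+R]$. Since $R\geq r(\eta_1)$ and $|\eta_i-\eta_j|\leq KR$, all the pairs $(\eta_i,R)$ are admissible, with values of $n$ and $E$ comparable to $n_p=n(\eta_1,R)$ and $E_p=E(\eta_1,R)$. The cubes $I_1\times\dots\times I_4$ have bounded overlap, so the pairs $(\eta_1,R)$ form a sparse family. Expanding $m\,m_p$ in a Fourier series on its cube, we obtain
\begin{equation}
|\Lambda(m\,m_p)|\ll\sup\Big|\int_Su_1u_2\overline{u_3u_4}\Big|,\qquad u_i=\chi_i\big((D_y-\eta_i)/R\big)u, \label{Tensor}
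\end{equation}
where the supremum is over all bumps $\chi_1,\dots,\chi_4$. The integral vanishes unless $I_1+I_2$ meets $I_3+I_4$, so we may assume that $|\eta_1+\eta_2-\eta_3-\eta_4|\leq4R$.

If $r(\eta_1)\geq R/2$, then $n_p\asymp1$, and \eqref{Tensor} is $O(n_p^{-8}E_p^4)$ by \eqref{Envelope}. Otherwise $\max|\eta_i-\eta_j|\geq KR/2$. After exchanging the indices $3$ and $4$ if necessary, we then have $|\eta_1-\eta_3|\geq KR/10$, and consequently $|\eta_2-\eta_4|\geq KR/20$. Let $\sigma_u$ be the spectral measure of $u$. Proposition \ref{Bilinear} bounds the integral in \eqref{Tensor} by
\[ \|u_1u_3\|_2^2+\|u_2u_4\|_2^2\ll\sigma_u(I_1)\sigma_u(I_3)+\sigma_u(I_2)\sigma_u(I_4)+n_p^{-8}E_p^4. \]
If a point $(\xi,\xi')$ lies in one of these squares $I_1\times I_3$ or $I_2\times I_4$, then $R\asymp|\xi-\xi'|$ and $\eta_1=\xi+O(R)$. The squares therefore have bounded overlap. Summing over $p$, and using Lemma \ref{SparseSum} and Proposition \ref{SupNorms}, we get
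\[ \|u\|_4^4\ll\sigma_u(\R)^2+\Big(\sum_pn_p^{-2}E_p^2\Big)^2\ll\|u\|_2^4+(1+\mathcal E)^2\ll1. \]
By Lemma \ref{Reduction}, this proves Theorem \ref{MainTheorem}. \qed

\end{document}
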